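\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk*}{Remark}
\newtheorem{quest}{Question}
\newtheorem*{quest*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\g}{\gamma}
\newcommand{\cu}{\subseteq}
\newcommand{\acts}{\curvearrowright}
\newcommand{\ov}{\overline}
\newcommand{\CAT}{{\rm CAT(0)}}

\begin{document}

\title{Deforming cubulations of hyperbolic groups into trees}
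\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any cocompact cubulation of a hyperbolic group can be deformed, after passing to a finite-index subgroup, into an action on a single tree whose vertex groups are quasiconvex and stay arbitrarily close to the original hyperplanes.

As a first application, every closed arithmetic hyperbolic $n$--manifold of simplest type has a finite cover that is homotopy equivalent to a compact non-positively curved cube complex of dimension $n$. The fundamental group of this cover acts freely, with undistorted orbits, on a product of $n$ trees. Both numbers are optimal.

As a second application, every finitely presented $C'(\frac16)$ group, and every hyperbolic group acting geometrically on a $\CAT$ square complex, is virtually a graph of finitely generated free groups, and is virtually free-by-free.
\end{abstract}

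\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

By a \emph{cubulation} of a group we mean a proper, cocompact action on a $\CAT$ cube complex. For a hyperbolic group $G$, a cubulation has strong consequences. By work of Agol \cite{Agol} and Haglund--Wise \cite{HW}, a finite-index subgroup of $G$ can be cut along embedded hyperplanes until nothing is left, acts freely on a finite product of trees, and embeds in a right-angled Artin group.

The constructions behind these statements are wasteful. Cubulations usually come from applying Sageev's construction \cite{Sag95} to a large family of walls, often extracted by compactness \cite{BW}. Neither the dimension of the cube complex nor the number of trees is then related to the dimension of $G$. If one drops equivariance, there is a sharp statement: Buyalo, Dranishnikov and Schroeder \cite{BDS} proved that every hyperbolic group $G$ quasi-isometrically embeds in a product of $\dim\partial_\infty G+1$ trees.

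Fioravanti and Hagen \cite{FH} showed that cubulations of hyperbolic groups are very flexible. By bending hyperplanes into one another, they reduced the number of orbits of hyperplanes to one. They also proposed the dimension as a measure of the complexity of a cubulation, but their bent hyperplanes still cross, and their procedure is not designed to lower it. In fact, the dimension cannot always be lowered: Jankiewicz \cite{Jan} constructed, for every $n$, a $C'(\frac16)$ group with no proper action on an $n$--dimensional $\CAT$ cube complex. This leads to the following question.

\begin{quest*}
\emph{How far can a cubulation of a hyperbolic group be simplified, if one is allowed both to deform it and to pass to a finite-index subgroup?}
\end{quest*}

\subsection*{From a cubulation to a tree}
Our main result is that all crossings between hyperplanes can be removed at once. The action is then no longer proper, but the failure of properness is confined to an arbitrarily small neighbourhood of the old hyperplanes.

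Let $\partial^2G$ be the space of pairs of distinct points of $\partial_\infty G$. Given a cubulation $G\acts X$, let $\mc L(X)\cu\partial^2G$ be the set of pairs that lie in the limit set of a single hyperplane. A \emph{quasiconvex splitting} of $G$ is a cocompact action, without inversions, on a simplicial tree $T$ with quasiconvex vertex- and edge-stabilisers. Let $\mc L(T)\cu\partial^2G$ be the set of pairs that lie in the limit set of a single vertex-stabiliser. We identify the boundary of $G$ with those of its finite-index subgroups.

\begin{thmintro}\label{thm:main}
Let $G\acts X$ be a cubulation of a hyperbolic group. Let $\Omega\cu\partial^2G$ be a closed, $G$--invariant set disjoint from $\mc L(X)$. Then a finite-index subgroup of $G$ has a quasiconvex splitting $T$ such that $\Omega$ is disjoint from $\mc L(T)$.
\end{thmintro}

Informally, every geodesic line in a vertex group runs alongside hyperplanes of $X$ again and again, each time for as long as we care to prescribe.

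\subsection*{Products of trees}
Applying Theorem~\ref{thm:main} to several cubulations in general position, we recover a proper action.

\begin{thmintro}\label{thm:transverse}
Let $X_1,\dots,X_n$ be cubulations of a hyperbolic group $G$. Suppose that $H_1\cap\dots\cap H_n$ is finite whenever each $H_i$ is a hyperplane-stabiliser of $X_i$. Then a finite-index subgroup of $G$ acts:
\begin{enumerate}
\item freely and cocompactly on a $\CAT$ cube complex of dimension at most $n$;
\item freely on a product of $n$ trees, with quasi-isometrically embedded orbits.
\end{enumerate}
\end{thmintro}

The dimensions of the $X_i$ play no role. Arithmetic lattices of simplest type in ${\rm SO}(n,1)$ are those defined by quadratic forms; when $n$ is even, all arithmetic lattices are of this type. The cocompact ones were cubulated by Bergeron, Haglund and Wise \cite{BHW}, and we will see that they virtually satisfy the hypothesis of Theorem~\ref{thm:transverse}.

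\begin{thmintro}\label{thm:arithmetic}
Let $M$ be a closed arithmetic hyperbolic $n$--manifold of simplest type, with $n\geq2$. Then some finite cover $M'$ is homotopy equivalent to a compact, non-positively curved cube complex of dimension $n$. Moreover, $\pi_1M'$ acts freely on a product of $n$ trees, with quasi-isometrically embedded orbits.
\end{thmintro}

Neither number can be lowered, since $\pi_1M'$ has cohomological dimension $n$. Buyalo and Schroeder \cite{BS} showed that $\HH^n$ quasi-isometrically embeds in a product of $n$ trees. By Theorem~\ref{thm:arithmetic}, in every dimension there is such an embedding that is equivariant under a cocompact lattice.

\subsection*{Graphs of free groups}
Subgroups that stay close to the hyperplanes cannot have larger dimension than the hyperplanes do. This gives our second application.

\begin{thmintro}\label{thm:dimension}
Let $G\acts X$ be a cubulation of a hyperbolic group, and suppose that every hyperplane-stabiliser has virtual cohomological dimension at most $m$. Then a finite-index subgroup of $G$ has a quasiconvex splitting all of whose vertex groups have cohomological dimension at most $m$.
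\end{thmintro}

For infinite $G$, one can always take $m=\dim X-1$. The case $m=1$ covers the standard two-dimensional examples, even when their cubulations have large dimension.

\begin{corintro}\label{cor:free}
Let $G$ be a hyperbolic group admitting a cubulation with virtually free hyperplane-stabilisers. For instance, $G$ can be:
\begin{itemize}
\item a hyperbolic group acting geometrically on a $\CAT$ square complex;
\item a finitely presented $C'(\frac16)$ group;
\item a random group at density less than $\frac16$ (with overwhelming probability).
\end{itemize}
Then a finite-index subgroup $G_0\leq G$ splits as a finite graph of finitely generated free groups, in which every edge group is quasiconvex in $G$ and is a free factor of the adjacent vertex groups. In particular, $G_0$ is free-by-free.
\end{corintro}

The free normal subgroup is allowed to have infinite rank. The closest earlier result that we know is due to Kielak and Linton \cite{KL}: a cubulated hyperbolic group of rational cohomological dimension two is virtually free-by-cyclic exactly when its second $\ell^2$--Betti number vanishes. Corollary~\ref{cor:free} needs no such vanishing, and it applies to groups of positive Euler characteristic.

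\begin{rmk*}[Strategy of the proof of Theorem~\ref{thm:main}]
A \emph{sweepout} is a height function on a finite cover. The proof has three steps.

First, we show that every cubulated hyperbolic group has sweepouts whose level sets are so crooked that their $r$--neighbourhoods contain no long geodesic, for any prescribed $r$. This is the main new ingredient. For free groups, it is proved by an induction on $r$ that resembles the stepping-up lemma of Erd\H{o}s and Hajnal \cite[Section~4.7]{GRS}. The general case follows by treating one orbit of hyperplanes at a time.

Second, we map $G$ to a cubulated hyperbolic group $\ov G$ in which all hyperplane-stabilisers become finite, as in Agol's proof of virtual specialness \cite{Agol}. We arrange that the geodesics in $\Omega$ remain quasi-geodesics, and we pull back a crooked sweepout from $\ov G$.

Third, for each height, we take the subcomplex of $X$ spanned by the hyperplanes that reach that height. Its components are automatically convex, and they are the vertex spaces of a tree. As hyperplanes are bounded in $\ov G$, each vertex space maps close to a level set. It therefore contains no geodesic from $\Omega$.
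\end{rmk*}

\subsection*{Further questions.}
We do not claim that the cube complex in Theorem~\ref{thm:arithmetic} is a manifold, nor that the trees are locally finite. Arithmeticity is only used to put cubulations in general position.

\begin{quest}
Let $n\geq4$. Can $M'$ be chosen homeomorphic to a non-positively curved cube complex? Does Theorem~\ref{thm:arithmetic} hold for all cubulated closed hyperbolic $n$--manifolds?
\end{quest}

Corollary~\ref{cor:free} provides one tree with free vertex groups. It does not provide a second tree on which these vertex groups act freely.

\begin{quest}
Does every group in Corollary~\ref{cor:free} virtually act freely on a product of two trees?
\end{quest}

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} states the known results that we need on separability and Dehn filling. Section~\ref{sec:sweep} constructs sweepouts, and Section~\ref{sec:tree} proves Theorem~\ref{thm:main}. Theorems~\ref{thm:transverse} and~\ref{thm:arithmetic} are deduced in Section~\ref{sec:products}, and Theorem~\ref{thm:dimension} and Corollary~\ref{cor:free} in Section~\ref{sec:dimension}.

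\section{Preliminaries.}\label{sec:prelim}

\subsection{Cubulated hyperbolic groups.}
Distances in a $\CAT$ cube complex are measured in the $1$--skeleton. Geodesics are edge paths, and they cross each hyperplane at most once. The \emph{carrier} of a hyperplane is the union of the cubes meeting it. In a cubulation, this is a convex subcomplex on which the hyperplane-stabiliser acts cocompactly.

A hyperbolic group is cubulated if and only if it is virtually compact special; see \cite[Theorem~1.1]{Agol} and \cite[Lemma~7.14]{Wise}. In this case, it is virtually torsion-free and its quasiconvex subgroups are separable \cite{HW}.

We say that a statement holds \emph{for all sufficiently deep} $G_0\lhd G$ if it holds for all finite-index normal subgroups contained in some fixed finite-index subgroup of $G$.

\begin{lem}\label{lem:deep}
Let $G\acts X$ be a cubulation of a hyperbolic group. Let $H\leq G$ be quasiconvex, let $H_1\leq H$ have finite index, and let $R\geq0$. For all sufficiently deep $G_0\lhd G$:
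\begin{enumerate}
\item distinct left cosets of $H$ in the same $G_0$--orbit are at distance $>R$;
\item $G_0\cap H\leq H_1$;
\item $G_0$ acts freely on $X$ and does not swap the sides of any hyperplane, and distinct hyperplanes in the same $G_0$--orbit have carriers at distance $>R$.
\end{enumerate}
\end{lem}
\begin{proof}
By separability, we can assume that every element of $G_0H$ of length $\leq R$ lies in $H$. If $k\in G_0$ and $d(gH,kgH)\leq R$, then $Hg^{-1}kgH\cu G_0H$ contains such an element, so $kgH=gH$. This proves~(1). Part~(2) follows from separability of $H_1$. Part~(3) follows from \cite[Lemma~2.12]{FH} and the fact that $G$ is virtually torsion-free.
\end{proof}

We write $\Lambda H$ for the limit set of a quasiconvex subgroup or convex subset $H$, and $\Lambda^2H\cu\partial^2G$ for the set of pairs of distinct points of $\Lambda H$. If $H$ is a quasiconvex subgroup, each compact subset of $\partial^2G$ meets only finitely many translates of $\Lambda^2H$. Hence the sets $\mc L(X)$ and $\mc L(T)$ from the introduction are closed.

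The \emph{height} of $H\leq G$ is the largest number of distinct cosets $g_iH$ for which $\bigcap g_iHg_i^{-1}$ is infinite; finite subgroups have height $0$. By \cite{GMRS}, quasiconvex subgroups have finite height, and they satisfy $\Lambda(H\cap H')=\Lambda H\cap\Lambda H'$.

\subsection{Dehn filling.}
If $G$ is hyperbolic relative to $\mc P$, the \emph{cusped graph} of \cite{GM08} is a locally finite hyperbolic graph with a proper $G$--action. It is obtained from a Cayley graph by attaching combinatorial horoballs to the cosets of the members of $\mc P$. The next statement collects results of Wise and of Agol--Groves--Manning.

\begin{thm}\label{thm:filling}
Let $H$ be an infinite quasiconvex subgroup of a cubulated hyperbolic group $G$. Then $G$ is hyperbolic relative to a finite collection $\mc P$ of quasiconvex subgroups, each virtually contained in a conjugate of $H$, with the following properties. There are a constant $\delta$ and a subset $Y\supseteq H$ of the cusped graph $Z$ such that:
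\begin{enumerate}
\item for every $R$, the elements of $G$ at distance $\leq R$ from $Y$ in $Z$ lie at bounded word distance from $H$.
\end{enumerate}
Moreover, for all sufficiently deep $G_0\lhd G$, the normal closure $K\leq G_0$ of the subgroups $G_0\cap P$, with $P\in\mc P$, satisfies:
\begin{enumerate}
\setcounter{enumi}{1}
\item $G/K$ is hyperbolic and cubulated;
\item the image of $H$ in $G/K$ is quasiconvex, of smaller height than $H$;
\item $K\backslash Z$ is $\delta$--hyperbolic, and the image of $Y$ in it is $\delta$--quasiconvex.
\end{enumerate}
\end{thm}

Here $\mc P$ is the peripheral structure induced by $H$. The set $Y$ is the image of the cusped graph of $H$ under the induced map. This map is Lipschitz and preserves depth, which gives~(1). By Lemma~\ref{lem:deep}(2), deep subgroups $G_0$ determine $H$--fillings whose kernels lie in any prescribed finite-index subgroups of the members of $\mc P$. Part~(2) is then the Malnormal Special Quotient Theorem \cite{Wise,AGM16}. Parts~(3) and~(4) are proved in the appendix of \cite{Agol} (Theorems~A.36 and~A.40 in the arXiv numbering), following \cite{AGM09}. For~(4), see also \cite[Sections~2--4]{GM21}. It is important that $\delta$ does not depend on $G_0$.

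\section{Sweepouts.}\label{sec:sweep}

Let a group act on a connected graph with finitely many orbits of vertices.

\begin{defn}
A \emph{sweepout} is a function $\tau$ from the vertex set to a totally ordered set that is invariant under a finite-index subgroup. Given an integer $r\geq0$, its \emph{$r$--slice} at level $t$ is
\[S_r(\tau,t)=\{x\mid \text{there are $y,z\in B(x,r)$ with } \tau(y)\leq t\leq\tau(z)\}.\]
We say that $\tau$ is \emph{$r$--admissible} if there is a bound on the length of a geodesic whose vertices all lie in a single $r$--slice.
\end{defn}

A sweepout takes finitely many values, and only their order matters. Every nonempty slice is contained in one whose level is a value of $\tau$, so it suffices to check admissibility at such levels.

\subsection{Trees.}

\begin{prop}\label{prop:sweep-tree}
Let a group $F$ act freely and cocompactly on a tree $T$. For every $r\geq0$, there is an $r$--admissible sweepout of $T$.
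\end{prop}
\begin{proof}
Subdivide $T$ once, and measure distances in the subdivision. Let $A$ be the set of old vertices. Set $C_r=A$ if $r$ is even, and let $C_r$ be the set of new vertices if $r$ is odd. For a function $h$ from $C_r$ to a totally ordered set, we write in this proof
\[S_r(h,t)=\{a\in A\mid \text{there are $y,z\in C_r\cap B(a,r)$ with } h(y)\leq t\leq h(z)\}.\]
It suffices to prove the following for every $r$, and to apply it with $2r$ in place of $r$.

\smallskip
{\bf Claim:} \emph{There are a function $h$ on $C_r$, invariant under a finite-index subgroup of $F$, and a constant $D$, such that every geodesic whose $A$--vertices lie in a single set $S_r(h,t)$ has length $<D$.}

\smallskip
As $F$ is residually finite, it has finite-index subgroups whose nontrivial elements move every vertex as far as we wish. For $r=0$, choose one that moves vertices by more than $2$, and let $h$ take distinct values on distinct orbits.

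Now assume that $h$ and $D$ are given for $r$. Write $C=C_r$ and $C'=C_{r+1}$. Choose a finite-index subgroup $F'\leq F$ that preserves $h$ and whose nontrivial elements move every vertex by more than $D+2$. Number the $F'$--orbits in $C$ by $1,\dots,M$, so that $h$ is non-decreasing with respect to the numbering. We call the number $\ell(c)$ of the orbit of $c$ its \emph{label}. Every slice of $\ell$ is contained in a slice of $h$, so $\ell$ also satisfies the Claim with constant $D$.

Fix a base vertex in $C'$. For $y\in C'$, project the path from the base vertex to $y$ into the finite graph $F'\backslash T$, and view it as a $1$--chain mod $2$. Let $x_j(y)$ be the restriction of this chain to the edges incident to the vertex labelled $j$. The function $x_j$ takes finitely many values, and it is invariant under the kernel of $F'\to H_1(F';\Z/2)$. If $y,y'$ are distinct neighbours of $c\in C$, then
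\[x_j(y)\neq x_j(y')\iff j=\ell(c).\]
Order the values of each $x_j$ arbitrarily, and set $h'=(x_1,\dots,x_M)$, with the lexicographic order. We show that $h'$ satisfies the Claim for $r+1$.

Fix a level $t=(t_1,\dots,t_M)$. For $y\in C'$, let $j(y)$ be the least $j$ with $x_j(y)\neq t_j$, or $M$ if there is none. We make two observations.
\begin{enumerate}
\item[(a)] If $y,y'$ are distinct neighbours of $c\in C$, then $\min\{j(y),j(y')\}\leq\ell(c)$, with equality whenever $j(y)\neq j(y')$.
\item[(b)] If $a\in S_{r+1}(h',t)$ and $y\in C'\cap B(a,1)$, then $B(a,r)$ contains a vertex of $C$ with label $\leq j(y)$.
\end{enumerate}
Part~(a) holds because $h'(y)$ and $h'(y')$ differ exactly in coordinate $\ell(c)$. Part~(b) is clear if $j(y)=M$, as $B(a,r)$ meets $C$. If $j(y)<M$ and (b) failed, the first $j(y)$ coordinates of $h'$ would be constant on $C'\cap B(a,r+1)$. On this set, $h'$ would then be everywhere $>t$ or everywhere $<t$, a contradiction.

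Consider a geodesic whose $A$--vertices lie in $S_{r+1}(h',t)$. After discarding at most two edges, its vertices are $y_0,c_1,y_1,\dots,c_q,y_q$, with $y_i\in C'$ and $c_i\in C$. Split $y_0,\dots,y_q$ into maximal \emph{runs} on which $j(y_i)$ is constant.

Take a run with value $j$ and at least two terms, and consider the subpath that it spans. By~(a), every $c_i$ on this subpath has label $\geq j$. Each $A$--vertex of the subpath is one of these $c_i$ if $r$ is even, and is adjacent to one if $r$ is odd. By~(b), it is also within distance $r$ of a vertex with label $\leq j$. So it lies in $S_r(\ell,j)$. Thus every run spans a subpath of length $<D$.

Suppose that a run with value $j$ is both preceded and followed by runs with larger values. By~(a), the two vertices $c_i$ that delimit it have label $j$. They are distinct, lie in the same $F'$--orbit, and are at distance $<D+2$, contradicting the choice of $F'$. Hence the values of successive runs first increase and then decrease. There are therefore at most $2M$ runs, and the geodesic has length at most $2M(D+2)+2$.
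\end{proof}

\subsection{Cube complexes.}

\begin{prop}\label{prop:sweep}
Let $G\acts X$ be a cubulation of a hyperbolic group. For every $r\geq0$, there is an $r$--admissible sweepout of $X$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:deep}(3), we can assume that the hyperplanes in each $G$--orbit are pairwise disjoint. Number these orbits by \emph{colours} $1,\dots,k$, and give each edge the colour of its dual hyperplane. We prove the following by induction on $j$; the case $j=k$ is the proposition.

\smallskip
{\bf Claim:} \emph{There are a sweepout $\tau$ and $D\geq1$ such that every geodesic that lies in an $r$--slice of $\tau$ and uses only colours $\leq j$ has length $<D$.}

\smallskip
For $j=0$, take $\tau$ constant. Assume that $\tau$ and $D$ are given for $j-1$. Renaming its values, we can assume that $\tau$ takes values in $(2r+1)\N\cu\Z$. Let $G_0\lhd G$ be a finite-index subgroup that preserves $\tau$ and satisfies Lemma~\ref{lem:deep}(3) with $R=D$.

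The hyperplanes of colour $j$ are dual to a tree $T_j$. Let $T$ be the universal cover of the finite graph $G_0\backslash T_j$, with deck group $F$. The quotient map lifts to a map $T_j\to T$. We obtain a map $p\colon X^{(0)}\to T^{(0)}$ that is equivariant with respect to a homomorphism $G_0\to F$. It sends edges of colour $j$ to edges, and collapses all others. Two edges of colour $j$ with the same image are dual to hyperplanes in the same $G_0$--orbit.

Set $r'=r+\max\tau$. By Proposition~\ref{prop:sweep-tree}, there is an $r'$--admissible sweepout $h$ of $T$. Define
\[\tau'(x)=\Big(\max\{h(v)\mid d(v,p(x))\leq\tau(x)\},\ \tau(x)\Big),\]
with the lexicographic order. This is a sweepout of $X$. Fix a value $(t,s)$ of $\tau'$ and write $S=S_r(\tau',(t,s))$. We show that:
\begin{enumerate}
\item[(a)] $p(S)\cu S_{r'}(h,t)$;
\item[(b)] for each $v\in T^{(0)}$, the set $S\cap p^{-1}(v)$ lies in a single $r$--slice of $\tau$.
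\end{enumerate}

Let $x\in S$, and pick $y,z\in B(x,r)$ with $\tau'(y)\leq(t,s)\leq\tau'(z)$. Then $h(p(y))\leq t$, while $h\geq t$ at some vertex within distance $\tau(z)$ of $p(z)$. This proves~(a).

For~(b), consider the following functions on $T^{(0)}$:
\[\alpha=d(\cdot,\{h\geq t\}),\qquad \beta=d(\cdot,\{h>t\}),\qquad \iota=\min\{\beta,\max\{\alpha,s\}\}.\]
We allow $\beta\equiv\infty$. The function $\iota$ is integer-valued and $1$--Lipschitz, and $\alpha\leq\iota\leq\beta$. For a vertex $u\in X$, the first coordinate of $\tau'(u)$ is $<t$ exactly when $\tau(u)<\alpha(p(u))$. It is $>t$ exactly when $\tau(u)\geq\beta(p(u))$. If it equals $t$, then $\tau'(u)$ compares to $(t,s)$ as $\tau(u)$ compares to $s$. In all cases, we obtain
\[\tau'(u)\leq(t,s)\ \Rightarrow\ \tau(u)\leq\iota(p(u)),\qquad \tau'(u)\geq(t,s)\ \Rightarrow\ \tau(u)\geq\iota(p(u)).\]
With $v=p(x)$, this gives $\tau(y)\leq\iota(v)+r$ and $\tau(z)\geq\iota(v)-r$. The interval $[\iota(v)-r,\iota(v)+r]$ contains exactly one multiple $\sigma(v)$ of $2r+1$. Since $\tau(y)$ and $\tau(z)$ are multiples of $2r+1$, we get $\tau(y)\leq\sigma(v)\leq\tau(z)$. So $x\in S_r(\tau,\sigma(v))$, proving~(b).

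Now let $\g$ be a geodesic in $S$ that uses only colours $\leq j$. By~(b) and the inductive hypothesis, every subpath of $\g$ without edges of colour $j$ has length $<D$. Hence two successive edges of colour $j$ are dual to distinct hyperplanes with carriers at distance $<D$. These hyperplanes lie in distinct $G_0$--orbits, so the two edges have distinct images in $T$. Thus $p(\g)$ does not backtrack, and it is a geodesic of $T$. By~(a), its length is bounded. This bounds the number of edges of colour $j$ in $\g$, and hence the length of $\g$.
\end{proof}

\section{Deforming a cubulation into a tree.}\label{sec:tree}

\subsection{Making hyperplanes bounded.}
Let $G$ be a finitely generated group, and let $\mc A$ be a family of maps $\Z\to G$. We call $\mc A$ \emph{uniform} if its members are quasi-geodesics with common constants. We say that $\mc A$ \emph{avoids} a subgroup $H$ if, for every $R$, there is a bound on the number of consecutive points that a member of $\mc A$ can have in the $R$--neighbourhood of a left coset of $H$. Neither notion depends on the word metric.

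\begin{prop}\label{prop:quotient}
Let $H_1,\dots,H_m$ be quasiconvex subgroups of a cubulated hyperbolic group $G$. Let $\mc A$ be a nonempty uniform family that avoids each $H_i$. Then there is a homomorphism $\phi\colon G\to\ov G$ to a cubulated hyperbolic group such that each $\phi(H_i)$ is finite and the family $\phi\circ\mc A$ is uniform.
\end{prop}
\begin{proof}
We first reduce to $m=1$. The free product of $G$ with the free group on $t_1,\dots,t_m$ is hyperbolic and cubulated. The subgroups $t_iH_it_i^{-1}$ generate a quasiconvex subgroup $H$, which is their free product. By normal forms, the nearest-point projection to $G$ of a left coset of $H$ is either a point or a left coset of some $H_i$. So $\mc A$ is uniform in the free product and avoids $H$.

Thus we have a single subgroup $H\leq G$, and we argue by induction on its height. If $H$ is finite, take $\phi$ to be the identity. Otherwise, let $\mc P$, $Z$, $Y$ and $\delta$ be given by Theorem~\ref{thm:filling}. For a deep subgroup $G_0$ and the corresponding kernel $K$, we use bars for images modulo $K$. By parts~(2) and~(3) of that theorem, it suffices to choose $G_0$ so that $\ov{\mc A}$ is uniform and avoids $\ov H$.

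\smallskip
{\bf Uniformity.} Each $P\in\mc P$ lies in a bounded neighbourhood of a coset of $H$, so $\mc A$ avoids $P$. As $G$ is hyperbolic and $P$ is quasiconvex, it follows that the members of $\mc A$ have uniformly bounded projections to the cosets of $P$. The distance formula \cite[Theorem~0.1]{Sisto} states that, for any sufficiently large threshold, word distance is comparable to distance in the coned-off graph plus the sum of the projection distances that exceed the threshold. Hence the members of $\mc A$ are uniform quasi-geodesics in the coned-off graph, and therefore also in $Z$.

Recall that $K\leq G_0$. If $G_0$ is deep enough, the map $Z\to\ov Z=K\backslash Z$ is thus isometric on all balls of any prescribed radius centred at points of $G$. Since $\ov Z$ is $\delta$--hyperbolic, the local-to-global principle \cite[Chapter~3]{CDP} shows that the members of $\ov{\mc A}$ are quasi-geodesics in $\ov Z$, with constants independent of $G_0$. The map $G/K\to\ov Z$ is Lipschitz, so $\ov{\mc A}$ is uniform in $G/K$.

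\smallskip
{\bf Avoidance.} There are a constant $R_0$ and a function $c(R)$, both independent of $G_0$, with the following property. If a segment of a member of $\ov{\mc A}$ has its endpoints within distance $R$ of a $\delta$--quasiconvex subset of $\ov Z$, then all but its first and last $c(R)$ points are within distance $R_0$ of that subset. By Theorem~\ref{thm:filling}(1), the elements of $G$ within distance $R_0$ of $Y$ lie within some word distance $R_1$ of $H$. Let $\lambda$ bound the distance between consecutive points of members of $\mc A$. We take $G_0$ so deep that Lemma~\ref{lem:deep}(1) also holds, with constant $2R_1+\lambda$.

Suppose that $\g\in\mc A$ and that $\ov\g(a),\dots,\ov\g(b)$ lie in the $R$--neighbourhood of a coset $\ov g\ov H$. Apply the above property to the set $\ov g\ov Y$. For $a+c(R)\leq i\leq b-c(R)$, we find $k_i\in K$ such that $\g(i)$ is within distance $R_0$ of $k_igY$ in $Z$. So $\g(i)$ is within word distance $R_1$ of $k_igH$. Consecutive cosets $k_igH$ lie in the same $G_0$--orbit and are at distance $\leq2R_1+\lambda$, so they all coincide. Since $\mc A$ avoids $H$, this bounds $b-a$ in terms of $R$. Hence $\ov{\mc A}$ avoids $\ov H$.
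\end{proof}

\subsection{The tree of a sweepout.}
Let $\tau$ be a sweepout of a cubulation. We say that a hyperplane \emph{meets level $t$} if its carrier has vertices $y,z$ with $\tau(y)\leq t\leq\tau(z)$.

\begin{prop}\label{prop:tree}
Let $G\acts X$ be a cubulation of an infinite hyperbolic group, and let $\tau$ be a $G$--invariant sweepout. Then $G$ has a quasiconvex splitting with the following property. Each vertex-stabiliser acts cocompactly on a convex subcomplex $E\cu X$, and there is a value $t$ of $\tau$ such that all hyperplanes crossing $E$ meet level $t$.
\end{prop}
\begin{proof}
We can assume that the values of $\tau$ are $1,\dots,M$. For a hyperplane $\w$, let $I(\w)\cu\R$ be the closed interval of levels that it meets. For a cube $c$ of positive dimension, let $I(c)$ be the intersection of the $I(\w)$ over the hyperplanes crossing $c$. For a vertex $x$, let $I(x)$ be the union of the $I(\w)$ over the hyperplanes whose carrier contains $x$.

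For every cube $c$, the set $I(c)$ is an interval with integer endpoints, and it contains the values of $\tau$ at all vertices of $c$. Moreover, $I(c)\cu I(c')$ if $c'$ is a face of $c$. Thus, for each $t\in\R$, the cubes with $t\in I(c)$ form a $G$--invariant subcomplex $X_t$.

Let $E$ be the component of $X_t$ containing a vertex $x$. Its vertices are exactly those separated from $x$ only by hyperplanes that meet level $t$, and it contains every cube that they span. This set of vertices is an intersection of halfspaces, so $E$ is convex. Since $G$ acts cocompactly on $X_t$, there are finitely many orbits of components, and each is acted upon cocompactly by its stabiliser. These stabilisers are therefore quasiconvex.

Consider the space
\[\mathbf X=\{(x,t)\in X\times\R\mid x\in X_t\}.\]
For $t\in(i,i+1)$, the complex $X_t$ is independent of $t$ and is contained in $X_i\cap X_{i+1}$. So $\mathbf X$ is a graph of spaces. Its vertex spaces are the components of the $X_i$, and its edge spaces are the components of the $X_{i+1/2}$. The group $G$ acts cocompactly and without inversions on the underlying graph $T$.

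Extend $\tau$ multilinearly over each cube. The graph of this extension lies in $\mathbf X$, and the fibres of $\mathbf X\to X$ are intervals. Hence $\mathbf X$ deformation retracts onto a copy of $X$. In particular, $\mathbf X$ is simply connected, so $T$ is a tree.
\end{proof}

We can now assemble the three steps.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Omega$ is empty, take $T$ to be a point. Otherwise $G$ is infinite, and we can assume that it is torsion-free. There is then a $G$--equivariant quasi-isometry $q\colon X^{(0)}\to G$. Call a bi-infinite geodesic of $X$ an \emph{$\Omega$--line} if its pair of endpoints lies in $\Omega$. The images of the $\Omega$--lines under $q$ form a uniform family $\mc A$.

This family avoids every hyperplane-stabiliser. Otherwise, for some $R$, there would be $\Omega$--lines with arbitrarily long segments in $R$--neighbourhoods of hyperplanes. Translate the midpoints of these segments into a compact set, and pass to a limit. As $\Omega$ is closed and invariant, we obtain an $\Omega$--line in the $R$--neighbourhood of a hyperplane. This contradicts $\Omega\cap\mc L(X)=\emptyset$.

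Apply Proposition~\ref{prop:quotient} to the stabilisers of representatives of the orbits of hyperplanes. We obtain $\phi\colon G\to\ov G$. Choose a cubulation $\ov G\acts\ov X$ and a vertex $\ov o\in\ov X$, and define $\pi\colon X^{(0)}\to\ov X^{(0)}$ by $\pi(x)=\phi(q(x))\cdot\ov o$. There is an integer $r$ such that:
\begin{enumerate}
\item[(a)] the vertex set of each carrier in $X$ has $\pi$--image of diameter $\leq r$;
\item[(b)] the $\pi$--image of each $\Omega$--line is at Hausdorff distance $\leq r$ from a bi-infinite geodesic of $\ov X$.
\end{enumerate}
Indeed, (a) holds because hyperplane-stabilisers act cocompactly on carriers and have finite image under $\phi$. Part~(b) follows from uniformity of $\phi\circ\mc A$ and the Morse lemma.

Proposition~\ref{prop:sweep} gives a $2r$--admissible sweepout $\ov\tau$ of $\ov X$. The function $\tau=\ov\tau\circ\pi$ is invariant under a finite-index subgroup of $G$. Let $T$ be the quasiconvex splitting of this subgroup provided by Proposition~\ref{prop:tree}.

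Suppose that $\Omega$ meets $\mc L(T)$. Then one of the convex subcomplexes $E$ from Proposition~\ref{prop:tree} contains an $\Omega$--line $\g$. All hyperplanes crossing $\g$ meet a common level $t$, and each vertex of $\g$ lies in the carrier of one of them. By~(a), we have $\pi(\g)\cu S_r(\ov\tau,t)$. By~(b), the slice $S_{2r}(\ov\tau,t)$ then contains a bi-infinite geodesic. This contradicts admissibility.
\end{proof}

\section{Applications.}

\subsection{Products of trees.}\label{sec:products}

\begin{proof}[Proof of Theorem~\ref{thm:transverse}]
Taking limit sets commutes with intersecting quasiconvex subgroups, so the hypothesis gives $\mc L(X_1)\cap\dots\cap\mc L(X_n)=\emptyset$. We replace the $X_i$ by trees, one at a time, keeping the intersection empty.

Suppose that we have found quasiconvex splittings $T_1,\dots,T_{i-1}$ of a finite-index subgroup such that
\[\Omega=\mc L(T_1)\cap\dots\cap\mc L(T_{i-1})\cap\mc L(X_{i+1})\cap\dots\cap\mc L(X_n)\]
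is disjoint from $\mc L(X_i)$. The set $\Omega$ is closed and invariant under this subgroup. Theorem~\ref{thm:main} gives a quasiconvex splitting $T_i$ of a further finite-index subgroup with $\Omega\cap\mc L(T_i)=\emptyset$.

In the end, we have a torsion-free finite-index subgroup $G'\leq G$ with quasiconvex splittings $T_1,\dots,T_n$ such that $\bigcap_i\mc L(T_i)=\emptyset$. If a nontrivial element of $G'$ were elliptic in every $T_i$, its pair of fixed points at infinity would lie in this intersection. So $G'$ acts freely on $\prod_iT_i$.

Let $V$ be a union of finitely many $G'$--orbits of vertices of the product that projects onto the vertex set of each $T_i$. Make $V$ into a connected graph by adding finitely many orbits of edges; it is then quasi-isometric to $G'$. Each edge $e$ of each $T_i$ partitions $V$ into two nonempty sets. The edges of $V$ joining these two sets fall into finitely many orbits under the quasiconvex subgroup $G'_e$. So these partitions form finitely many orbits of quasiconvex walls, and $G'$ acts cocompactly on the dual $\CAT$ cube complex $X'$ \cite{Sag97,HrW}. Two walls coming from the same tree do not cross, so $\dim X'\leq n$.

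A vertex of $X'$ orients the edges of each $T_i$ consistently, with all but finitely many pointing towards a base vertex. It therefore determines a vertex of $T_i$. The resulting map from the vertices of $X'$ to those of $\prod_iT_i$ is equivariant and does not decrease $\ell_1$ distances. Hence $G'\acts X'$ has trivial vertex-stabilisers. Being cocompact, the action is proper, and it is free because $G'$ is torsion-free. Orbits are then quasi-isometrically embedded in $X'$, and so also in $\prod_iT_i$.
\end{proof}

To put hyperplanes of $\HH^n$ in general position, we use congruence conditions on their normal vectors, in the spirit of Millson \cite{Millson}.

\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
There are a totally real number field $k\cu\R$, with ring of integers $\mc O$, and a quadratic form $Q$ on $k^{n+1}$ with the following properties. The form $Q$ has signature $(n,1)$, its nontrivial Galois conjugates are definite, and a conjugate of $\pi_1M$ is commensurable with ${\rm SO}(Q,\mc O)$. Passing to a finite cover, we can assume that $\Gamma=\pi_1M$ consists of matrices in ${\rm SO}(Q,\mc O)$ congruent to the identity mod $3$.

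Each $v\in\mc O^{n+1}$ with $Q(v)>0$ determines a totally geodesic hyperplane $P_v=v^\perp\cap\HH^n$, on which its $\Gamma$--stabiliser acts cocompactly \cite{Millson,BHW}. Let $e_1,\dots,e_{n+1}$ be the standard basis. For $1\leq i\leq n$, consider the $\Gamma$--invariant set
\[V_i=\{v\in\mc O^{n+1}\mid Q(v)>0,\ v\equiv e_i \bmod 3\}.\]
If $w\in\Z^{n+1}$ and $Q(w)>0$, then $e_i+3mw\in V_i$ for large $m$, and the directions of these vectors converge to that of $w$. So the $P_v$ with $v\in V_i$ are dense among all hyperplanes of $\HH^n$. In particular, any two points of $\partial_\infty\HH^n$ are strictly separated by one of them. By the boundary criterion of Bergeron and Wise \cite{BW}, the cube complex $X_i$ dual to a suitable finite set of $\Gamma$--orbits of these hyperplanes is a cubulation of $\Gamma$. Each of its hyperplane-stabilisers is the stabiliser of some $P_v$ with $v\in V_i$.

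Pick $v_i\in V_i$ for $1\leq i\leq n$. The matrix formed by the first $n$ coordinates of these vectors has determinant $\equiv1\bmod3$, so the $v_i$ are linearly independent over $\R$. A nontrivial element of $\Gamma$ preserving every $P_{v_i}$ would have its axis in all of them. The $n$ vectors $v_i$ would then be orthogonal to a $2$--dimensional subspace of $\R^{n+1}$, which is impossible.

Thus Theorem~\ref{thm:transverse} applies to $X_1,\dots,X_n$. The resulting finite-index subgroup is the fundamental group of a compact non-positively curved cube complex of dimension $\leq n$. This complex is aspherical, so it is homotopy equivalent to the corresponding cover $M'$, and its dimension is exactly $n$.
\end{proof}

\subsection{The dimension of vertex groups.}\label{sec:dimension}
To deduce Theorem~\ref{thm:dimension}, we need a set $\Omega$ that detects all quasiconvex subgroups with large limit set. The proof merges covers at widely separated scales, a standard technique in dimension theory (cf.\ \cite{BL}).

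\begin{prop}\label{prop:dimension}
Let $G\acts X$ be a cubulation of a hyperbolic group. Let $d\geq0$, and suppose that $\dim\Lambda\w\leq d$ for every hyperplane $\w$. There is a closed, $G$--invariant set $\Omega\cu\partial^2G$, disjoint from $\mc L(X)$, such that every quasiconvex subgroup $E\leq G$ with $\Lambda^2E\cap\Omega=\emptyset$ satisfies $\dim\Lambda E\leq d$.
\end{prop}
\begin{proof}
In this proof, we identify hyperplanes with their carriers. Fix a vertex $o\in X$ and a visual metric $\varrho$ on $\partial_\infty X$, comparable to $e^{-\epsilon(\xi\cdot\eta)_o}$. Write $|\w|=d(o,\w)$. Choose $\kappa$ so that every bi-infinite geodesic with endpoints in some $\Lambda\w$ lies in the $\kappa$--neighbourhood of $\w$.

Say that a subset of $\partial_\infty X$ is \emph{$(\rho,C)$--covered} if it is the union of $d+1$ families of sets of diameter $\leq C\rho$, where distinct members of each family are at distance $\geq\rho$.

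By Lemma~\ref{lem:deep}(3), we can partition the hyperplanes into finitely many classes $\mc W_a$, indexed by $a\in\Z/N$, so that distinct members of a class are as far apart as we wish. Taking this distance large in terms of the hyperbolicity constant, there is $C\geq1$ such that:
\begin{enumerate}
\item[(a)] $\Lambda\w$ is $(\rho,C)$--covered whenever $0<\rho\leq e^{-\epsilon|\w|}$;
\item[(b)] $\varrho(\Lambda\w,\Lambda\w')\geq C^{-1}e^{-\epsilon\max\{|\w|,|\w'|\}}$ for distinct $\w,\w'$ in the same class;
\item[(c)] if $\w$ is unbounded and a geodesic ray from $o$ to $\xi$ is within distance $\kappa$ of $\w$ at time $s$, then $\varrho(\xi,\Lambda\w)\leq Ce^{-\epsilon s}$.
\end{enumerate}

For a single hyperplane, (a) is the theorem of Buyalo and Lebedeva \cite{BL} that the capacity dimension of the boundary of a hyperbolic group equals its topological dimension. To make the constant uniform, let $x$ be the vertex of $\w$ closest to $o$. On $\Lambda\w$, we have $(\xi\cdot\eta)_o=|\w|+(\xi\cdot\eta)_x$ up to a bounded error. There are finitely many orbits of pairs $(\w,x)$, so the spaces $(\Lambda\w,e^{\epsilon|\w|}\varrho)$ are uniformly bi-Lipschitz to members of a finite list.

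For~(b), a ray from $o$ to a point of $\Lambda\w$ stays uniformly close to $\w$ after time $|\w|$. So rays to $\Lambda\w$ and $\Lambda\w'$ have separated by time $\max\{|\w|,|\w'|\}$, up to a bounded error. For~(c), cocompactness shows that every point of an unbounded hyperplane $\w$ is uniformly close to a bi-infinite geodesic in $\w$. It is therefore uniformly close to a ray from $o$ to a point of $\Lambda\w$.

\smallskip
{\bf Choice of $\Omega$.} Choose $L$ so that $\theta=e^{-\epsilon L}$ satisfies $6(C+1)\theta<1$. Then choose an integer $\ell$ that exceeds $2\kappa$ plus the diameter of any bounded hyperplane, and satisfies
\[Ce^{-\epsilon\ell}<\tfrac13e^{-\epsilon(\kappa+(N+1)L)}.\]
Call a geodesic \emph{tame} if none of its segments of length $\ell$ lies in the $\kappa$--neighbourhood of a hyperplane. Let $\Omega$ be the set of pairs of endpoints of tame bi-infinite geodesics. Limits of tame geodesics are tame, so $\Omega$ is closed. It is $G$--invariant and, by the choice of $\kappa$, disjoint from $\mc L(X)$.

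For $i\geq1$, let $Z_i$ be the union of the $\Lambda\w$ with $\w\in\mc W_{i\bmod N}$ and $|\w|\leq(i-1)L$. By~(a) and~(b), the set $Z_i$ is $(\theta^i,C)$--covered. Let $U_i$ be its open $\frac13\theta^i$--neighbourhood. Then $U_i$ is the union of families $\mc U_i^0,\dots,\mc U_i^d$ of open sets of diameter $\leq(C+\frac23)\theta^i$, and distinct members of each family are at distance $\geq\frac13\theta^i$.

\smallskip
{\bf Covering $\Lambda E$.} Let $E$ be quasiconvex with $\Lambda^2E\cap\Omega=\emptyset$. We claim that each $\xi\in\Lambda E$ lies in infinitely many $U_i$. Consider a geodesic ray from $o$ to $\xi$; it stays at bounded distance from $E\cdot o$. If it had a tame subray, a limit of $E$--translates of this subray would be a tame bi-infinite geodesic with endpoints in $\Lambda E$, which is excluded.

So there are arbitrarily large $s$ such that, during $[s,s+\ell]$, the ray stays within distance $\kappa$ of some hyperplane $\w$. This hyperplane is unbounded, and $|\w|\leq s+\kappa$. Pick $i$ with $\w\in\mc W_{i\bmod N}$ and $s+\kappa\leq(i-1)L<s+\kappa+NL$. Then $\Lambda\w\cu Z_i$, and (c) gives
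\[\varrho(\xi,Z_i)\leq Ce^{-\epsilon(s+\ell)}<\tfrac13\theta^i.\]
This proves the claim.

By compactness, for every $i_0$ there is $i_1$ with $\Lambda E\cu U_{i_0}\cup\dots\cup U_{i_1}$. Fix $0\leq b\leq d$. For $i_0\leq i\leq i_1$, consider the equivalence relation on $\mc U_i^b\cup\dots\cup\mc U_{i_1}^b$ generated by having nonempty intersection. Let $\mc V_i^b$ be the family of unions of equivalence classes. Its members are pairwise disjoint open sets.

We show by downward induction on $i$ that they have diameter $\leq(C+1)\theta^i$. This is clear for $i=i_1$. For $i<i_1$, the members of $\mc V^b_{i+1}$ have diameter $\leq(C+1)\theta^{i+1}<\frac16\theta^i$, so each meets at most one member of $\mc U^b_i$. Hence each member of $\mc V_i^b$ either belongs to $\mc V^b_{i+1}$ or lies in the $\frac16\theta^i$--neighbourhood of a member of $\mc U_i^b$. This gives the bound.

Thus $\mc V_{i_0}^0\cup\dots\cup\mc V_{i_0}^d$ is an open cover of $\Lambda E$ with multiplicity $\leq d+1$ and mesh $\leq(C+1)\theta^{i_0}$. As $i_0$ is arbitrary, $\dim\Lambda E\leq d$.
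\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
We can assume that $G$ is torsion-free. If $m=0$, then $\mc L(X)=\emptyset$, and we apply Theorem~\ref{thm:main} with $\Omega=\partial^2G$. Suppose that $m\geq1$. By Bestvina--Mess \cite{BM}, a nontrivial quasiconvex subgroup $H\leq G$ has cohomological dimension $\dim\Lambda H+1$. It thus suffices to apply Theorem~\ref{thm:main} to the set $\Omega$ given by Proposition~\ref{prop:dimension} with $d=m-1$.
\end{proof}

The passage from a graph of free groups with separable subgroups to a free-by-free structure is known (cf.\ \cite{JS}). We include the short argument.

\begin{proof}[Proof of Corollary~\ref{cor:free}]
Hyperplanes of $\CAT$ square complexes are trees. The walls used to cubulate $C'(\frac16)$ groups in \cite{Wise04}, and random groups at density less than $\frac16$ in \cite{OW}, are trees embedded in the Cayley complex. In all three cases, hyperplane-stabilisers act properly and cocompactly on trees, so they are virtually free.

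By Theorem~\ref{thm:dimension} and Stallings' theorem \cite{Stallings}, a finite-index subgroup $G'\leq G$ has a quasiconvex splitting $T$ whose vertex groups are finitely generated and free. Let $e$ be an edge of $T$ with endpoint $v$. By Hall's theorem \cite{Hall}, $G'_e$ is a free factor of a finite-index subgroup of $G'_v$. By Lemma~\ref{lem:deep}(2), this subgroup contains $G_0\cap G'_v$ for all sufficiently deep $G_0\lhd G'$. The Kurosh subgroup theorem then shows that $G_0\cap G'_e$ is a free factor of $G_0\cap G'_v$. There are finitely many $G'$--orbits of pairs $(e,v)$, and $G_0$ is normal, so one choice of $G_0$ works for all pairs. The action $G_0\acts T$ is the required splitting.

Finally, $G_0$ surjects onto the fundamental group of the graph $G_0\backslash T$, which is free. The kernel is the fundamental group of a countable tree of free groups in which all edge groups are free factors. Build this tree one vertex at a time. Each step replaces the group constructed so far with its free product with a free group. Hence the kernel is free.
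\end{proof}

\end{document}
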